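# Optimal Cluster Recovery by Computing the Posterior of the Sparse Labeled Stochastic Block Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the labeled stochastic block model (LSBM) with $n$ items and bounded average degree. Every algorithm then misclassifies a constant fraction of the items. The best possible clustering is determined by the posterior distribution, a Gibbs measure on exponentially many assignments.

We show that this distribution can be computed. For two symmetric clusters, any finite set of labels and every signal-to-noise ratio except the critical one, we sample the posterior to total variation error $n^{-A}$ and compute the likelihood to a factor $1\pm n^{-A}$. The time is polynomial for each fixed $A$. The same holds for any number of clusters under two conditions on the local tree. Consequently, above the Kesten–Stigum threshold, a polynomial-time algorithm for two symmetric clusters misclassifies on average at most $n^{-A}$ more items than the best algorithm with unlimited computation. Earlier algorithms were known to be optimal up to $o(n)$ items.

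## 1 Introduction

In community detection, one observes noisy pairwise interactions and tries to recover the groups that produced them. The standard benchmark is the stochastic block model (SBM). Its labeled version [1] allows several kinds of interaction, such as ratings or signs.

Yun and Proutiere [2] asked how few items can be misclassified in the LSBM, and whether an efficient algorithm attains that number. For diverging degrees, they found the optimal exponential rate and an algorithm achieving it. For bounded degrees, Decelle, Krzakala, Moore and Zdeborová [3] proposed to work with the posterior distribution of the clusters, from which every optimal decision can be derived. Many of their predictions about limiting error fractions are now theorems. These theorems give no access to the posterior itself, which is a frustrated spin system with long-range order whenever two symmetric clusters are detectable.

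In this paper we compute the posterior to any inverse-polynomial accuracy. This answers the algorithmic question of [2] for bounded degrees, with an additive error far smaller than one item.

**Main results.** Each item $v\in[n]$ independently receives a cluster $\sigma_v\in[K]$, with law $\alpha$. Given the clusters, each pair independently receives a label $x_{uv}\in\{0,\dots,L\}$, with
$$\mathbb P(x_{uv}=\ell\mid\sigma)=w_\ell(\sigma_u,\sigma_v)/n\qquad(\ell\ge1).$$
The vector $\alpha$ and the symmetric matrices $w_\ell$ are known, have positive entries, and do not depend on $n$. We write $\mathbb P(x)$ for the likelihood and $\pi_x=\mathbb P(\sigma=\cdot\mid x)$ for the posterior. Operations on real numbers have unit cost.

We call the posterior *tractable* if, for every $A>0$, there is a randomized polynomial-time algorithm that maps $x$ to an assignment, with law $\hat\pi_x$, and a number $\hat Z$, such that for large $n$
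$$\mathbb E\,\|\hat\pi_x-\pi_x\|_{TV}\le n^{-A},\qquad \mathbb P\big(|\hat Z/\mathbb P(x)-1|>n^{-A}\big)\le n^{-A}.$$

In the *binary symmetric* LSBM, the two clusters are equally likely, and label $\ell$ has rate $a_\ell$ within clusters and $b_\ell$ across them. Its signal-to-noise ratio is
$$\tau=\sum_{\ell=1}^L\frac{(a_\ell-b_\ell)^2}{2(a_\ell+b_\ell)},$$
and $\tau=1$ is the Kesten–Stigum threshold.

**Theorem 1.** *The posterior of the binary symmetric LSBM is tractable whenever $\tau\ne1$.*

For general models we use the local tree. Its root has a cluster drawn from $\alpha$. A vertex in cluster $a$ has $\mathrm{Poisson}(\alpha_bw_\ell(a,b))$ children in cluster $b$ joined to it by label $\ell$. Cut the tree at depth $r$, and call the vertices at that depth the *boundary*. We observe the tree and its labels. Each non-boundary vertex is also *pinned* independently with probability $t$, meaning that its cluster is observed.

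Let $\Delta\subset\mathbb R^K$ be the probability simplex and $|\cdot|$ the Euclidean norm. Let $q_r^+(t)$ and $q_r^-(t)$ be the mean squared norm of the root's posterior when the boundary clusters are, respectively, revealed and hidden. With revealed boundary, this posterior is a backward martingale in $r$. Denote its limiting law by $\nu_t$, and put $q(t)=\lim_r q_r^+(t)$.

Now give each boundary vertex independent side information, whose posterior has a law $\mu$ on $\Delta$ with mean $\alpha$. For a boundary vertex $u$, replace its side information by each of the $K$ possible clusters in turn. Its *influence* $J_u$ is the diameter of the resulting set of root posteriors. Put $\chi_r(t,\mu)=\mathbb E\sum_uJ_u^2$. Our two conditions are that, as $r\to\infty$,
$$\text{(T1)}\quad\sup_{t\in[0,1]}\big(q_r^+(t)-q_r^-(t)\big)\to0,\qquad\qquad\text{(T2)}\quad\sup_{t\in[0,1]}\chi_r(t,\nu_t)\to0 .$$
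They say that the belief propagation fixed point is unique and stable.

**Theorem 2.** *The posterior of any LSBM satisfying (T1) and (T2) is tractable.*

Theorem 1 is not a special case, since (T1) fails at $t=0$ when $\tau>1$.

As in [2], let $\mathrm{err}(\hat\sigma)$ be the number of misclassified items, minimized over permutations of the cluster names.

**Theorem 3.** *Consider the binary symmetric LSBM with $\tau>1$. For every $A>0$ there is a polynomial-time estimator $\hat\sigma$ such that, for large $n$,*
$$\mathbb E\,\mathrm{err}(\hat\sigma)\le\min_{\sigma^\star}\mathbb E\,\mathrm{err}(\sigma^\star)+n^{-A},$$
*where the minimum is over all estimators. The same holds under (T1) and (T2) if errors are counted without permuting the cluster names.*

The exponent of the running time depends on $A$ and on the model, and we do not try to optimize it. We do not treat $\tau=1$, or symmetric models with $K\ge3$ above their tree reconstruction threshold.

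Section 2 discusses earlier work and examples. Section 3 presents the change-of-measure argument behind the polynomially small errors. Section 4 describes the algorithm and outlines its analysis. Full proofs are in the appendices.

## 2 Related Work and Applications

### 2.1 Related work

We group earlier results by how much of the posterior they capture.

**Detectability.** In the binary symmetric SBM, a clustering correlated with the truth can be found exactly when $\tau>1$ [4, 5]. The labeled threshold was conjectured in [1]. Impossibility for $\tau<1$ was proved in [6], and Stephan and Massoulié [7] gave an algorithm for $\tau>1$, which we use as a subroutine.

**Optimal recovery rate.** For diverging degrees, [8] gives the threshold for exact recovery and [2] the optimal error exponent. For bounded degrees and two symmetric clusters, Mossel, Neeman and Sly [9] attained the optimal error fraction for large $\tau$. Yu and Polyanskiy [10] extended this to all $\tau>1$. See [11] for more clusters and [12] for a robust algorithm. These bounded-degree guarantees allow $o(n)$ excess errors, against $n^{-A}$ in Theorem 3.

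**Sampling and counting on sparse graphs.** Glauber dynamics mixes rapidly on the SBM when the couplings are at most a small constant over the square root of the degree [13]. Run at a higher temperature than the posterior, it finds a correlated clustering for large $\tau$ [14]. Recent work reaches sharp thresholds in unplanted models: the antiferromagnetic Ising model up to Kesten–Stigum [15], counting on random regular graphs in the replica-symmetric phase [16], and sampling colorings up to non-reconstruction [17]. These results do not cover a posterior with detectable clusters.

**Posterior sampling in dense models.** Montanari and Wu [18] sample spiked matrix posteriors in Wasserstein distance. The closest result to ours is due to Li [19], who samples the posterior of Gaussian $\mathbb Z_2$ synchronization above its threshold. His total variation error tends to zero, with no running-time guarantee for a prescribed inverse-polynomial error. To our knowledge, Theorem 1 gives the first polynomial-time total variation sampler for the bounded-degree SBM throughout its detectable phase.

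**Techniques.** We use several known ideas:

- the random-walk reduction from sampling to crude counting, due to Sinclair and Jerrum [20];
- recursion on cavity graphs [21], decimation [22], and decorrelation by revealing random coordinates [23];
- multilevel Monte Carlo recursions [24] and calibration on cells [25];
- the stringy tree lemma [26], and its use for fixed points in [10];
- reverse hypercontractivity [27].

### 2.2 Applications

**The binary SBM.** With edge probabilities $a/n$ and $b/n$, the posterior is tractable if $(a-b)^2\ne2(a+b)$. Theorem 3 applies if $(a-b)^2>2(a+b)$.

**Sampled and signed networks.** Suppose a dense binary SBM has edge probabilities $a,b\in(0,1)$, and each pair is inspected with probability $\delta/n$. Theorems 1 and 3 apply with $\tau=\delta(a-b)^2/((a+b)(2-a-b))$. Signed networks are another case with $L=2$.

**Any number of clusters.** The following claim is proved in Appendix B. Its second case covers generic models of large constant degree.

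**Claim 4.** *Conditions (T1) and (T2) hold (i) in the binary symmetric LSBM with $\tau<1$; and (ii) for $w=d\,w^0$ with $d$ large, if the $K$ vectors $(\sum_b\alpha_bw^0_\ell(a,b))_{\ell\ge1}$, $a\in[K]$, are distinct.*

**Uncertainty about a clustering.** Given any proposed clustering and any $s$, one can compute to within $n^{-A}$ the posterior probability that it misclassifies at most $s$ items.

## 3 Rare Instances: Change of Measure by Conditioning

An average-case estimate says little about events of probability $n^{-A}$. We therefore suppose that our likelihood estimator fails on such an event, and condition on it. Conditioning costs only $A\log n$ in relative entropy, and this cost is shared among the $n$ items. We show that the estimator still works under the conditioned law, which is a contradiction.

**Instances and admissible laws.** Fix $t$, and pin each item independently with probability $t$. An *instance* $I$ on $N\le n$ items consists of their labels, the set of pinned items, and the clusters of those items. Label probabilities remain $w/n$. Let $\mathbb P_N$ be the law of $(I,\sigma)$. When items are deleted, the others are renumbered in order.

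A law $\tilde{\mathbb P}$ on $n$ items is *admissible* if it is invariant under permutations of the items and $\tilde{\mathbb P}\le n^A\mathbb P_n$. Let $\tilde{\mathbb P}_N$ be its restriction to $N$ items, and $D_N=KL(\tilde{\mathbb P}_N\|\mathbb P_N)$. The sequence $D_N$ is nondecreasing and at most $A\log n$. Hence
$$\zeta_N:=\frac{\log n}{n}+\sum_{j=0}^{N-1}2^{-j}(D_{N-j}-D_{N-j-1})\quad\text{satisfies}\quad\sum_{N\le n}\zeta_N\le(2A+1)\log n.\tag{1}$$
Constants $C,c$ below never depend on $n$, $t$ or $\tilde{\mathbb P}$.

The analysis also uses $g$ *hints*: independent uniform items, given together with their clusters. The algorithm does not see them. Let $m_v^g\in\Delta$ be the $\tilde{\mathbb P}_N$-posterior of $\sigma_v$ given $I$ and the hints.

**Removing a neighborhood.** Explore the graph of nonzero labels breadth first from $v$, ordering children at random. Let $U$ be the set of items at distance less than $r$. The exploration is *regular* if the edges touching $U$ form a tree with at most $\log^2n$ vertices. It then produces:

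- the ordered tree $T$, with its labels and the pins in $U$, but without item names;
- the *cavity instance* $I'$ obtained by deleting $U$, with $N_T=N-|U|$ items and clusters $\sigma'$;
- the positions $u=(u_1,\dots,u_k)$ in $I'$ of the boundary vertices.

Consider the local tree with all rates multiplied by $N/n$. Let $p_T(a,\xi)$ be the probability of observing $T$ with root cluster $a$ and boundary clusters $\xi$, divided by $\prod_i\alpha_{\xi_i}$. For boundary messages $y=(y_1,\dots,y_k)$, define
$$Z_T(y)=\sum_{a,\xi}p_T(a,\xi)\prod_iy_i(\xi_i),\qquad F_T(y)(a)=\frac1{Z_T(y)}\sum_\xi p_T(a,\xi)\prod_iy_i(\xi_i).$$
Thus $F_T$ is belief propagation on $T$. For finite measures, write $H^2(P,Q)=\sum(\sqrt P-\sqrt Q)^2$.

**Lemma 5.** *Let $\tilde{\mathbb P}$ be admissible and $N\ge n/2$. Let $P$ be the law of $(T,u,I',\sigma',\sigma_v)$ under $\tilde{\mathbb P}_N$, with irregular explorations sent to an extra point. For $|T|\le\log^2n$ and $u\in[N_T]^k$, put*
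$$Q_1(T,u,I',\sigma',a)=\tilde{\mathbb P}_{N_T}(I',\sigma')\,N_T^{-k}\,p_T(a,\sigma'_{u_1},\dots,\sigma'_{u_k}).$$
*Then $H^2(P,Q_1)\le C\zeta_N$.*

So even after conditioning, a neighborhood behaves like a fresh tree attached to the cavity instance.

## 4 The Recursive Cavity Algorithm and its Accuracy

The algorithm has four parts, and pseudo-code is given in Appendix A. Throughout, we assume the hypothesis of Theorem 1 or of Theorem 2. We identify each cluster with a vertex of $\Delta$. For vectors indexed by items, we put $\langle f,f'\rangle=N^{-1}\sum_vf_v\cdot f'_v$, with norm $\|\cdot\|$. We write $\mathrm{emp}(f)$ for the empirical law of the entries, and $W_1$ for the Wasserstein distance.

**Part 1: A calibrated summary.** We first find a coarse estimate of the marginals whose averages over a few large cells are very accurate.

**Proposition 6.** *For all small $\eta>0$ and all $A$, there are $\epsilon\in(0,\eta)$, a constant $C_1$, and a polynomial-time procedure with the following properties when $N\ge(1-2\epsilon)n$ and $t\ge C_1\log n/n$.*

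*It outputs a partition $S_0,S_1,\dots$ of the items, with $|S_0|\le\eta^2N$ and $|S_j|\ge cN$ for $j\ge1$. It also outputs a vector $z\in\Delta^N$ that is constant on each cell. For every admissible law and $g\le\log^{3/2}n$, with $\tilde{\mathbb P}_N$-probability at least $1-C/n$,*
$$\|z-m^g\|\le\eta,\qquad W_1(\mathrm{emp}(m^g),\nu_t)\le\eta,\qquad\max_{j\ge1}\Big|\frac1{|S_j|}\sum_{v\in S_j}(z_v-m^g_v)\Big|\le C\sqrt{\frac{\log n}n}.\tag{2}$$

**Part 2: Successive improvements of the marginals.** To estimate the marginal of $v$, we remove its neighborhood, estimate the boundary marginals recursively, and apply $F_T$. Condition (T2) makes errors contract provided that they have no common drift. We use the summary to remove that drift. A multilevel estimator measures it cheaply enough to allow $\log_2n$ levels of recursion.

**Proposition 7.** *For suitable $\eta$, a polynomial-time procedure maps instances to vectors $Y\in\Delta^N$ such that, for $t\ge C_1\log n/n$ and every admissible law,*
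$$\sum_{(1-\epsilon)n-1\le N\le n}\tilde{\mathbb E}_N\|Y-m^1\|^2\le C\log n.$$

**Part 3: The likelihood up to a polynomial factor.** We estimate the likelihood of a large random sub-instance by decimation. We then add the remaining items one at a time, predicting their labels from $Y$. Let $s_0=\lceil C_1\log n\rceil$.

**Proposition 8.** *For every $A$ and $s_0\le s<n$, there is a randomized polynomial-time estimate $\hat Z(x,\xi)>0$, defined for $\xi\in[K]^s$, with*
$$\sum_{x,\xi}\mathbb E\hat Z(x,\xi)\le n+1,\qquad\mathbb P\big(\hat Z(x,\sigma_{1:s})<n^{-C}\,\mathbb P(x,\sigma_{1:s})\big)\le n^{2-A}.$$

**Part 4: A random walk.** We use these estimates as conductances on the tree of partial assignments, with exact weights at the leaves. Excursions from the root visit the leaves in proportion to the posterior. The first bound in Proposition 8 limits the length of an excursion, and the second limits the variance. This yields Theorems 1 and 2.

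## A The Algorithm

Let $w_-$ and $w_+$ be the smallest and largest rates. Let $\Delta^+$ be the closed $c_0$-neighborhood of $\Delta$ in $\mathbb R^K$. We take $c_0$ so small that all entries of $w_\ell y$ lie in $[w_-/2,2w_+]$ for $y\in\Delta^+$. Let $\Pi$ be the projection onto this convex set. The constants $r,\eta,M$ are chosen in D.3. Every call uses fresh randomness and knows the pinning rate.

**Algorithm 1: $\mathrm{Marg}_{h+1}(I,v)$.** The base procedure $\mathrm{Marg}_0$ returns $\alpha$.

1. Explore from $v$ to depth $r$. If the exploration is irregular, return $\alpha$.
2. Compute the summary $(S_j),z$ of $I'$, as in D.2.
3. For a uniform item $u$ of $I'$, write $Y^{(i)}=\mathrm{Marg}_i(I',u)$. Consider
$$s=\mathbb E|Y^{(h)}-z_u|^2,\qquad b_j=\mathbb E[Y^{(h)}-z_u\mid u\in S_j]\quad(j\ge1).$$
Each has the form $\mathbb E\phi(u,Y^{(h)})$. For $i=0,\dots,h$, average $M^{h-i+1}$ independent copies of $\phi(u,Y^{(i)})-\phi(u,Y^{(i-1)})$, omitting the second term if $i=0$. Sum these averages to obtain $\hat s$ and $\hat b_j$. Put $\hat b_0=0$.
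4. For each boundary item $u_i\in S_j$, put $y_i=z_{u_i}$ if $\hat s>5\eta^2$. Otherwise put $y_i=\mathrm{Marg}_h(I',u_i)-\hat b_j$.
5. Return $F_T(\Pi y_1,\dots,\Pi y_k)$.

We put $Y_v=\mathrm{Marg}_{\lceil\log_2n\rceil}(I,v)$, replaced by $\alpha$ if a polynomial time limit is exceeded.

The *data* of a new item are its pin indicator, its cluster, and its labels to the old items. Let $\hat q(\cdot\mid I)$ be the law these data would have if the old clusters were independent with laws $Y_v$. This is an explicit mixture of product laws.

**Algorithm 2: one likelihood trial for an instance $I$ on $n$ items.**

1. Permute the items at random, and choose an integer $N_0$ uniformly in $[(1-\epsilon)n,n]$. Let $I_N$ be the instance on the first $N$ items.
2. Give the items of $I_{N_0}$ independent uniform times in $[0,1]$, and visit the unpinned ones in that order. At an item $v$ with time $\lambda$, form $\hat q$ from the other $N_0-1$ items. Treat earlier choices as pins, and run Algorithm 1 with rate $t+(1-t)\lambda$. Draw the cluster of $v$ from $\hat q$ conditioned on its labels. Let $\xi$ be the resulting assignment, and $Q(\xi)$ the product of the probabilities used.
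3. Let $R$ be the product, over $N_0\le N<n$, of the $\hat q(\cdot\mid I_N)$-probability of the observed part of the data of item $N+1$.
4. Return $X=R\,\mathbb P_{N_0}(I_{N_0},\xi)/Q(\xi)$.

## B Properties of the Tree Recursion

### B.1 Elementary bounds

Suppose that $i$ vertices of $U$ are pinned, and let $c_v$ be the number of children of $v$. Put
$$\omega_T=t^i(1-t)^{|U|-i}\prod_{v\in U}1/c_v!.$$
We write $\Lambda_T$ for any quantity $\omega_TC^{|T|}$ in which $C$ depends only on $(\alpha,w)$. For fixed $r$,
$$\textstyle\sum_T\Lambda_T\le C_r.\tag{3}$$
Indeed, the sum $G_r$ of $C^{|T|}\prod1/c_v!$ over ordered trees of depth at most $r$ satisfies $G_r=Ce^{G_{r-1}}$.

Unless $a$ contradicts a pin at the root, $C^{-|T|}\le p_T(a,\xi)/\omega_T\le C^{|T|}$. On $(\Delta^+)^k$, the map $F_T$ takes values in $\Delta$. Both $F_T$ and $Z_T/\omega_T$, with their first two derivatives in $y$ and $N/n$, are bounded there by $C^{|T|}$.

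Fix all messages except the $i$-th. That message enters only through a vector $w_\ell y_i$. Hence $Z_T$ changes by a factor at most $C_0$ as $y_i$ varies in $\Delta^+$, where $C_0$ denotes a constant independent of $r$. Since $Z_T$ and $Z_TF_T$ are linear in $y_i$, for $y_i\in\Delta$ and $y_i'\in\Delta^+$ we get
$$|F_T(y_i')-F_T(y_i)|=\Big|\sum_a(y_i'-y_i)(a)\frac{Z_T(a)}{Z_T(y_i')}\big(F_T(a)-F_T(y_i)\big)\Big|\le C_0J_i|y_i'-y_i|.\tag{4}$$
Here the influence $J_i$ does not depend on $y_i$. Finally, at $N=n$,
$$\chi_r(t,\mu)=\sum_T\int Z_T\sum_iJ_i^2\,d\mu^{\otimes k}.\tag{5}$$

### B.2 Proof of Claim 4

Reveal each boundary cluster independently with probability $\lambda$. Revealing $u$ is a martingale step of size at most $J_u$. Differentiating in $\lambda$ gives $q_r^+-q_r^-\le\sup_\mu\chi_r(t,\mu)$. So it suffices to bound this supremum.

(i) Name the clusters $\pm1$ and write $w_\ell(a,b)=d_\ell(1+\theta_\ell ab)$, so that $\tau=\sum d_\ell\theta_\ell^2$. Given the observations, the clusters on the path from $u$ to the root form a two-state Markov chain. Across an edge of strength $\theta$, its transition probabilities differ by $|\theta|(1-z^2)/(1-\theta^2z^2)\le|\theta|$, for some $z\in[-1,1]$. These differences multiply along the path. Hence $\chi_r\le2\tau^r$.

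(ii) Each step along the path has the form $y\mapsto y'$, with $y'(a)\propto z(a)(w_\ell y)(a)$. Here $z$ is the posterior of the path vertex given its pin and its off-path subtrees. The derivative contains the factor $\mathrm{diag}(y')-y'y'^{\top}$. So the step is $C(1-\max_az(a))$-Lipschitz, with $C$ independent of $d$.

By the Mecke formula for Poisson processes, the off-path subtrees are independent local trees given the clusters on the path. The label counts at a vertex already identify its cluster with error probability $Ce^{-cd}$. Thus $\mathbb E(1-\max z)\le Ce^{-cd}$, given any cluster. The expected number of paths is at most $(Cd)^r$, so $\chi_r\le(Cde^{-cd})^r$. ∎

### B.3 Two symmetric clusters with $\tau>1$

Represent a posterior by its mean $y\in[-1,1]$, and put $\bar q(t)=\nu_t(y^2)=2q(t)-1$. All laws in this subsection are symmetric. Write $\mu\preceq\mu'$ if $\mu(\phi)\le\mu'(\phi)$ for every even convex $\phi$. This is the Blackwell order.

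Let $S_a\mu$ be the image of $\mu$ under $y\mapsto ay$. Two independent observations combine according to
$$(\mu*\mu')(\phi)=\iint(1+yy')\,\phi(z)\,d\mu(y)\,d\mu'(y'),\qquad z=\frac{y+y'}{1+yy'}.$$
Let $\mathcal B\mu$ be the average of $S_{\theta_1}\mu*\dots*S_{\theta_D}\mu$ over the edges from the root. Let $\delta_\pm$ be uniform on $\{\pm1\}$, and put
$$\mathcal P_{t,\lambda}\mu=t\big(\lambda\delta_\pm+(1-\lambda)\delta_0\big)+(1-t)\mathcal B\mu .$$
These operations preserve $\preceq$. The map $\mathcal P_{t,1}$ is the pinned recursion, and it fixes $\nu_t$. The map $\mathcal P_{t,0}$ describes the deletion of a fraction $t$ of the vertices.

The next lemma is the stringy tree lemma of [26], with a remainder term.

**Lemma 9.** *We have $S_a\mathcal B\mu\preceq\mathcal BS_a\mu$ for $a\in[0,1]$. For smooth even convex $\phi$,*
$$\tfrac d{da}\big|_{a=1}(S_a\mathcal B\mu-\mathcal BS_a\mu)(\phi)\ge c\,\mu(y^2)^2\min\phi''.$$

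*Proof.* For laws supported in a compact subinterval of $(-1,1)$, differentiation gives
$$\tfrac d{da}\big|_{a=1}\big(S_a(\mu*\mu')-S_a\mu*S_a\mu'\big)(\phi)=2\iint yy'\,(z\phi'(z)-\phi(z))\,d\mu\,d\mu'.$$
This is nonnegative. Indeed, $z\phi'-\phi$ increases with $|z|$, and for given $|y|,|y'|$ the value of $|z|$ is larger when $yy'>0$.

Hence $b\mapsto S_{a/b}(S_b\mu*S_b\mu')(\phi)$ is nonincreasing on $[a,1]$, which gives $S_a(\mu*\mu')\preceq S_a\mu*S_a\mu'$. By induction, the first assertion holds for each fixed set of edges from the root.

Each such set therefore contributes nonnegatively to the derivative. Since $\phi-\frac12(\min\phi'')y^2$ is convex, it remains to treat $\phi=y^2$. For this function, the displayed integral is at least $4\mu(y^2-y^4)\,\mu'(y^2-y^4)$. Keep only the contribution of two edges with a given label for which $\theta_\ell\ne0$. ∎

**Lemma 10.** *Let $\tau>1$.*

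1. *$q_r^+(t)-q_r^-(t)\le(1-t)^r$.*
2. *For small $t>0$ and every $\mu\ne\delta_0$, we have $\liminf_R\mathcal P_{t,0}^R\mu(y^2)\ge\bar q(t)-Ct$, with $C$ independent of $\mu$.*
3. *Condition (T2) holds, $\bar q(t)\ge1-1/\tau$, and $\sup_t(q_r^+(t)-q(t))\to0$.*

*Proof.* (1) We compare by degradation, as in [10]. Suppose $S_a\mu\preceq\mu'$, and put $a'=t+(1-t)a$. For even convex $\phi$ and $y\in[0,1]$,
$$t(\phi(1)-\phi(a'))\ge t(1-a')\phi'(a')=(1-t)(a'-a)\phi'(a')\ge(1-t)(\phi(a'y)-\phi(ay)).$$
With Lemma 9, this gives $S_{a'}\mathcal P_{t,1}\mu\preceq\mathcal P_{t,1}\mu'$. Start from $\mu=\delta_\pm$, $\mu'=\delta_0$ and $a=0$. After $r$ steps $a=1-(1-t)^r$, and testing against $y^2$ proves (1). In particular, for $t>0$, $\mathcal P_{t,1}^R\mu(y^2)\to\bar q(t)$ for every $\mu$.

*A bound on the total influence.* Write $\mathcal P=\mathcal P_{t,\lambda}$ and $\mu_j=\mathcal P^{R-j}\mu$. Let $\phi_j$ be the first variation at $\mu_j$ of the functional $\mu'\mapsto\mathcal P^j\mu'(y^2)$. Thus $\phi_0=y^2$. For $j\ge1$, summing over trees of depth $j$ with the deleted subtrees removed,
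$$\phi_j(y)=\sum_T\sum_i\int Z_TF_T^2\big|_{y_i=y}\,d\mu_j^{\otimes(k-1)}.$$
This function is even, and (3) justifies termwise differentiation.

Both $Z_T$ and $Z_TF_T$ are affine in $y_i$. Therefore $\partial_i^2(Z_TF_T^2)=2Z_T(\partial_iF_T)^2$, and $Z_T^2\,\partial_iF_T$ does not depend on $y_i$. Since $Z_T$ varies by a bounded factor, $|\partial_iF_T|$ is comparable to $J_i$. So $\phi_j$ is convex and $\max\phi_j''\le C\min\phi_j''$, uniformly in $j$. For $\lambda=1$, (5) shows that $\phi_j''$ is comparable to $\chi_j(t,\mu_j)$.

Put $\kappa_j=\frac d{da}\big|_{a=1}\mathcal P^jS_a\mu_j(y^2)=\mu_j(y\phi_j')\ge0$. Then $\kappa_0\le2$, and Lemma 9 gives
$$\kappa_j-\kappa_{j+1}=\tfrac d{da}\big|_{a=1}(S_a\mathcal P\mu_{j+1}-\mathcal PS_a\mu_{j+1})(\phi_j)\ge\big(t\lambda+c(1-t)\mu_{j+1}(y^2)^2\big)\min\phi_j''.$$
Summing over $j$,
$$\sum_{j<R}\max\phi_j''\le\frac C{t\lambda+(1-t)\min_j\mu_j(y^2)^2}.\tag{6}$$

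*A lower bound on the signal.* Let $p=\mu(y^2)$. Given the root cluster $\sigma$, the sum $\sum_i\theta_iy_i$ over its children has mean $\sigma\tau p$ and variance $\tau p$. By Cauchy–Schwarz,
$$\mathcal P\mu(y^2)\ge(1-t)\frac{\tau p}{1+\tau p}.\tag{7}$$
The right side is increasing in $p$, and exceeds $p$ for $0<p<1-t-1/\tau$.

(2) Take $t<p_*:=(1-1/\tau)/2$. By (7), after finitely many steps we may assume $\mu(y^2)\ge p_*$. This bound then persists for every $\lambda$. By (6),
$$\tfrac d{d\lambda}\mathcal P^R_{t,\lambda}\mu(y^2)=t\sum_{j<R}(\phi_j(1)-\phi_j(0))\le Ct.$$
Integrate in $\lambda$ and use (1).

(3) By (7), $\bar q(t)\ge\bar q(0)\ge1-1/\tau$. Write $\chi_j=\chi_j(t,\nu_t)$. Applying (6) with $\lambda=1$ and $\mu=\nu_t$ gives $\sum_j\chi_j\le C$, uniformly in $t$.

Split each path at depth $j$. By (4) and the conditional independence of the subtrees, $\chi_r\le C\chi_j\chi_{r-j}$. Summing over $j$ gives $(r-1)\chi_r\le C$, which proves (T2).

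Finally, fix a small $t_0$. For $t\ge t_0$, (1) gives uniform convergence of $q_r^+$. For $t\le t_0$, we have $q_r^+(t)\le q_r^+(t_0)$. Also $\mathcal P_{t,1}\mu\succeq\mathcal P_{t_0,0}\mu$, so (2) gives $q(t)\ge q(t_0)-Ct_0$. Let $r\to\infty$ and then $t_0\to0$. ∎

## C Proof of Lemma 5

For a set $W$ of items, let $f_W$ be the density of $\tilde{\mathbb P}$ with respect to $\mathbb P$, restricted to the labels, clusters and pins inside $W$. Let $V=[N]$. We first replace $f_V$ by $f_{V\setminus U}$, and then compute.

**Removing the neighborhood from the density.** List $U$ as $v_1,v_2,\dots$ in exploration order, and put $V_j=V\setminus\{v_1,\dots,v_j\}$. By Cauchy–Schwarz,
$$\big(\sqrt{f_V}-\sqrt{f_{V\setminus U}}\big)^2\le2\sum_{j\le|U|}j^2\big(\sqrt{f_{V_{j-1}}}-\sqrt{f_{V_j}}\big)^2.$$
To bound the $\mathbb P$-expectation of the $j$-th term, sum over the items $v_2,\dots,v_j$ and the ordered tree that joins them.

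Each of its $j-1$ edges has an endpoint outside $V_{j-1}$. Given everything inside $V_{j-1}$, these edges are therefore present with probability at most $(C/n)^{j-1}$. The random ordering contributes a factor at most $\prod1/c_v!$. For fixed sets, $H^2\le KL$ and exchangeability bound the expected square by $D_{N-j+1}-D_{N-j}$.

By the bound used in (3), the sum over trees with $j$ vertices decays faster than any exponential in $j$. Hence
$$H^2(f_V\mathbb P,\ f_{V\setminus U}\mathbb P)\le C\zeta_N.$$

**Irregular explorations.** Sum in the same way over the full exploration tree. For each fixed $U$, $\mathbb Ef_{V\setminus U}=1$. An irregular exploration has either more than $\log^2n$ vertices, or an extra edge that touches $U$ and joins two tree vertices. Such an edge costs a factor $C|T|^2/n$. So these explorations have mass at most $C/n$ under $f_{V\setminus U}\mathbb P$.

**Regular explorations.** Fix $(T,u,I',\sigma')$ with distinct $u_i$, and fix the clusters in $U$. There are $N^{|U|-1}e^{O(|T|^2/n)}$ ways to name the non-root items of $U$. Each of the $|U|-1+k$ edges contributes its rate divided by $n$.

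Let $\hat\alpha$ be the empirical law of $\sigma'$. The zero labels at an item of $U$ in cluster $a$ contribute
$$\exp\Big(-\frac Nn\sum_{b,\ell}\hat\alpha_bw_\ell(a,b)+O(|T|/n)\Big).$$
These are the Poisson factors of the local tree, with $\hat\alpha$ in place of $\alpha$. Summing over the unobserved clusters in $U\setminus\{v\}$, we find that
$$(f_{V\setminus U}\mathbb P)(T,u,I',\sigma',a)=Q_1e^{\Theta},\qquad|\Theta|\le C|T|\big(|\hat\alpha-\alpha|+|T|/n\big).\tag{8}$$
Hoeffding's inequality and admissibility give $\tilde{\mathbb E}|\hat\alpha-\alpha|^2\le C\log n/n$. By (3), dropping $e^\Theta$ costs $C\log n/n$ in $H^2$. Tuples $u$ with a repeated entry have $Q_1$-mass at most $C/n$. The triangle inequality and data processing for $H$ finish the proof. ∎

## D Performance of the Algorithm: Proofs of Theorems 1 and 2

By Claim 4 and Lemma 10, under the hypothesis of either theorem, (T2) holds and $q_r^+\to q$ uniformly in $t$.

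### D.1 Preliminary lemmas

**Lemma 11.** *Let $P,Q$ be finite measures on $\Omega\times[K]$, with conditional laws $p(\omega),q(\omega)$ on $[K]$. For any possibly randomized map $Y:\Omega\to\Delta$,*
$$\int|Y-p|^2dP\le2\int|Y-q|^2dQ+72H^2(P,Q).$$

*Proof.* Fix $\omega$, with masses $P,Q$, and put $d=|\sqrt{Pp}-\sqrt{Qq}|$. Then $|\sqrt P-\sqrt Q|\le d$, and $\sqrt P|p-q|\le2\sqrt P|\sqrt p-\sqrt q|\le4d$. Hence $\sqrt P|Y-p|\le\sqrt Q|Y-q|+6d$. Square and sum. ∎

Fix $R$ and $B$. Call an item *usable* if its ball of radius $R$ is a tree and all items in the ball have degree at most $B$. A *local average* is an average, over items, of a bounded function of this ball that takes a default value at unusable items. The function may depend on labels, clusters, pins and independent side information.

**Lemma 12.** *Under $\mathbb P_N$ with $N\ge n/2$, a local average deviates from its mean by more than $s\le1$ with probability at most $2e^{-cns^2}$.*

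*Proof.* Changing one label, or the marks of one item, changes a bounded number of summands. Generate the labels from independent uniform variables, so that a label can be nonzero only if its variable is at most $C/n$. Expose the items in order, each with its variables towards earlier items.

The martingale increment of the sum is at most $C(1+d)$, where $d$ counts the newly exposed variables below $C/n$. This count is independent of the past and has bounded exponential moments. The Chernoff bound applies. ∎

The usual coupling of breadth-first search with a branching process identifies the mean. For $N\ge(1-2\epsilon)n$, it is the corresponding tree expectation, up to an error that vanishes uniformly in $t$ as $n,B\to\infty$ and $\epsilon\to0$.

**Lemma 13.** *For every $\delta>0$ there are $\epsilon>0$ and a vector $o=o(I,\sigma)\in\Delta^N$ with the following property. Let $N\ge(1-2\epsilon)n$, and let $\psi$ be computed from $I$ and independent randomness, with $|\psi_v|\le2$. With $\mathbb P_N$-probability at least $1-e^{-c\log^2n}$,*
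$$W_1(\mathrm{emp}(o),\nu_t)\le\delta,\qquad|\langle\psi,\sigma-o\rangle|\le\delta.$$

*Proof.* For usable $v$, let $o_v$ be the depth-$R$ map $F_T$ evaluated at the true boundary clusters. Otherwise let $o_v=\alpha$. Take $R$ large, then $B$ large and $\epsilon$ small.

On the tree, the depth-$R$ posterior has mean squared distance $q_R^+-q$ from its limit. Lemma 12, applied to a finite net of Lipschitz functions, therefore gives the first assertion. It also shows that at most $\delta N/100$ items are unusable.

Sample $\lceil\log^2n\rceil$ independent uniform items. By Hoeffding's inequality, their average of $\psi_v\cdot(\sigma_v-o_v)$ is within $\delta/4$ of the full average. Discard the unusable items, and those whose ball meets the ball of an earlier usable one. The second event has conditional probability $O(\log^2n/n)$ at each step. So at most a fraction $\delta/20$ is discarded, except with probability $e^{-c\log^2n}$.

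Condition on $I$, on $\psi$, on the sample, and on all clusters outside the interiors of the retained balls. We may assume that the empirical law of these clusters is within $n^{-1/4}$ of $\alpha$. The factors due to zero labels are computed as in Appendix C. They show that the conditional law of the remaining clusters is within a factor $1+o(1)$ of the product of the tree posteriors. Under that product, the retained terms are independent and centered. Apply Hoeffding's inequality again. ∎

### D.2 Part 1: Proof of Proposition 6

Fix a small $\delta$. In this subsection, "with high probability" means with $\mathbb P_N$-probability $1-O(n^{-A-2})$. We first construct cells, with $|S_0|\le C\delta N$, and a vector $z$ such that with high probability
$$\|z-\sigma\|^2\le1-q(t)+C\delta,\qquad\max_{j\ge1}\Big|\frac1{|S_j|}\sum_{v\in S_j}(z_v-\sigma_v)\Big|\le C_{\delta,A}\sqrt{\frac{\log n}n}.\tag{9}$$

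Suppose that an estimator $f$ satisfies the first bound. Round it to a grid of mesh $\delta$, and take its level sets as cells. Move the cells smaller than $cN$ to $S_0$, with $c$ small enough that they contain at most $\delta N$ items. Put $z=\alpha$ on $S_0$. On each other cell, let $z$ be an estimate of the average of $\sigma$, projected onto $\Delta$.

The average minimizes the squared error on a cell. So (9) follows if these estimates have error $O(\sqrt{\log n/n})$. It remains to find $f$ and the estimates.

**The local case.** Suppose that (T1) holds, or that the model is binary symmetric with $\tau>1$ and $t\ge t_0$. The constant $t_0>0$ is chosen below. In both cases $q_R^-(t)\ge q(t)-\delta$ for large $R$.

Let $f_v=F_T(\alpha,\dots,\alpha)$ at depth $R$, with default value $\alpha$. Lemma 12 gives the first bound in (9). The sum of $\sigma$ over a level set, divided by $N$, is a local average. We estimate it by its value in one simulated instance with the same $N$ and $t$. Lemma 12 gives the required accuracy.

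**The binary case with $\tau>1$ and $t<t_0$.** We use the scalar notation of B.3. Choose $\kappa<1$ with $\kappa^2\tau>1$. Then choose $t_0<\min(\delta,1-\sqrt\kappa)$ small enough for Lemma 10(2), and take $\epsilon\le t_0/8$.

Split the items into $V_1$, of size $\lfloor(1-t_0)n\rfloor$, and three nearly equal sets $V_2,V_3,V_4$. The last three sets go into $S_0$. Pins are used only in the last step.

*Step 1: a list containing a biased set.* We use two published results.

- **Weak recovery** [7, Proposition 2]. For two clusters of equal size and signal-to-noise ratio above 1, a polynomial-time algorithm finds a partition whose correlation with the truth is bounded away from zero. It succeeds with probability at least $1/2$ for large $n$.
- **Reverse hypercontractivity** [27]. On a finite product probability space, let $T_\rho$ keep each coordinate with probability $\rho$ and resample it otherwise. If $p'<p<1$ and $\rho\le(1-p)/(1-p')$, then $\|T_\rho\phi\|_{p'}\ge\|\phi\|_p$ for all $\phi\ge0$.

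Let $n'$ be an even integer nearest to $\sqrt\kappa\,n$. With high probability, $|\sum_{V_1}\sigma_v|\le C\sqrt{n\log n}$. By Stirling's formula, a random $n'$-subset of $V_1$ is then exactly balanced with probability at least $n^{-C}$. Draw polynomially many subsets, so that with high probability one is balanced. We analyze the first such subset, conditionally on $\sigma$.

On each subset, keep each label, zero or not, with probability $\kappa n/n'$. Otherwise replace it by an independent label. Choose the replacement law so that the overall probability of replacing by $\ell\ge1$ is $(1-\kappa)d_\ell/n'$. The output has label probabilities $d_\ell(1+\kappa\theta_\ell\sigma_u\sigma_v)/n'$, so its signal-to-noise ratio is $\kappa^2\tau$. Run weak recovery on it. Let $\phi$ be the success probability as a function of the output labels, so that $\mathbb E\phi\ge1/2$.

For a single pair, let $\mathcal K$ be the replacement kernel and $\nu$ the output law. For a constant $\rho<1$, we have $\mathcal K(\ell,\ell')\ge(1-\rho)\nu(\ell')$ for all $\ell,\ell'$. Thus $\mathcal K=\mathcal K'T_\rho$, where $\mathcal K'$ also maps the input law to $\nu$. Choose $p>0$ with $\rho\le(1-p)/(1+p)$. Applying the kernels to all pairs, Jensen's inequality and reverse hypercontractivity give
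$$\mathbb E(\mathcal K\phi)^{-p}\le\mathbb E(T_\rho\phi)^{-p}\le1/\mathbb E\phi^p\le2.$$
So $\mathcal K\phi\ge n^{-C}$ with high probability. Repeat the replacement polynomially many times. With high probability, the resulting list contains a set $S\subset V_1$ with $|\sum_S\sigma_v|\ge cn$.

*Step 2: independent side information.* Fix $\ell$ with $\theta_\ell\ne0$. For $v\in V_2$, let $\iota_v$ indicate that $v$ has no label $\ell$ towards $S$. Given $\sigma$ and $S$, these indicators are independent. Their means are
$$p_\pm=\prod_{u\in S}\big(1-d_\ell(1\pm\theta_\ell\sigma_u)/n\big),\qquad\text{according as }\sigma_v=\pm1.$$
These numbers differ by at least a constant, and are determined by $|S|$ and $\sum_S\sigma_u$. We enumerate all possible values of that sum.

For a small constant $\gamma>0$, draw $\xi_v\in\{\pm1\}$ with conditional mean $\gamma(2\iota_v-p_+-p_-)/(p_+-p_-)$. Guesses for which this is not possible are dropped. For the correct guess, the $\xi_v$ are independent with means exactly $\gamma\sigma_v$. So with high probability $\{v\in V_2:\xi_v=1\}$ is again a biased set.

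Repeat the operation from $V_2$ to $V_3$, and then from $V_3$ to $V_1$, decreasing $\gamma$ each time. Each step uses labels that have not been examined before. Outside the failure events, one entry of the polynomial list is therefore a vector $\xi$ on $V_1$ with independent entries of mean $\gamma\sigma_v$. Given $\sigma$, it is independent of the labels inside $V_1$.

For each entry, compute the depth-$R$ tree posteriors inside $V_1$, with boundary messages $\gamma\xi_u$. Call the result $f$, and set it to zero at all other items, including the unusable ones. Take $R$ and $B$ large. By Lemma 10(2) and Lemma 12, the correct entry satisfies with high probability
$$2|\langle f,\sigma\rangle|-\|f\|^2\ge\bar q(t_0)-C\delta\ge\bar q(t)-C\delta.\tag{10}$$

*Step 3: selection and calibration.* Put $\theta_0=0$ and $G_{vu}=\theta_{x_{vu}}-n^{-1}\sum_\ell d_\ell\theta_\ell$. Then $\mathbb E[G_{vu}\mid\sigma]=\tau\sigma_v\sigma_u/n$. For vectors $f,f'$ supported on $V_1$ with entries in $[-1,1]$, define
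$$\Gamma(f,f')=\frac{n^2}{\tau^2N^2|V_4|}\sum_{v\in V_4}\ \sum_{u\ne u'}G_{vu}G_{vu'}f_uf'_{u'}.$$
Given $\sigma$ and the list, its mean is $\langle f,\sigma\rangle\langle f',\sigma\rangle+O(1/n)$. The terms indexed by $v$ are independent, and bounded by $C(1+\deg v)^2$. Truncate them at $\log^4n$ and apply Bernstein's inequality. With high probability, the error is at most $C\sqrt{\log n/n}$ simultaneously for all listed vectors and the indicators of all their cells.

Select the $f$ that maximizes $2\sqrt{\Gamma(f,f)_+}-\|f\|^2$. It satisfies (10), so $|\langle f,\sigma\rangle|$ is bounded away from zero. Change its sign, if needed, so that the sum of $f_v\sigma_v$ over pinned items is nonnegative. By the Chernoff bound, $\langle f,\sigma\rangle>0$ except with probability $e^{-ctn}$. This is negligible when $C_1$ is large.

Now (10) is the first bound of (9), in scalar form. Also $\Gamma(\mathbf 1_{S_j},f)/\sqrt{\Gamma(f,f)}$ estimates $\langle\mathbf 1_{S_j},\sigma\rangle$ to the required accuracy. This proves (9) in all cases.

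**From (9) to (2).** Lemma 13 with $\psi=z$ gives, with high probability,
$$\|z-o\|^2=\|z-\sigma\|^2-1+2\langle z,\sigma-o\rangle+\|o\|^2\le C\delta.\tag{11}$$
Hence $W_1(\mathrm{emp}(z),\nu_t)\le C\sqrt\delta$. Apply the lemma again with $\psi=m^g-z$, taking a union bound over the $K^g$ possible clusters of the hints. With high probability, $\langle m^g-z,\sigma-z\rangle\le C\sqrt\delta$.

Under an admissible law, these events and (9) fail with probability $O(n^{-2})$. Condition on the instance, the hints and the summary. By Markov's inequality, the conditional failure probability is at most $1/n$, except with probability $C/n$. The conditional mean of $\sigma$ is $m^g$. Taking conditional means gives $\|m^g-z\|^2\le C\sqrt\delta$ and the last bound in (2). Choosing $\delta$ small in terms of $\eta$ completes the proof. ∎

### D.3 Part 2: Proof of Proposition 7

For a uniform item $v$, put
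$$e_h(N,g)=\tilde{\mathbb E}_N|\mathrm{Marg}_h(I,v)-m_v^g|^2,\qquad e_{-1}=1.$$
Since the algorithm does not see the hints, orthogonality of martingale increments gives
$$\tilde{\mathbb E}_N|m_v^{g+k}-m_v^g|^2=e_h(N,g+k)-e_h(N,g).\tag{12}$$
Let $g\le\log^{3/2}n$ and $N\ge(1-2\epsilon)n+\log^2n$. We bound $e_{h+1}(N,g)$.

**Step 1: independent boundary messages.** Add the hints to both measures in Lemma 5. Under $Q_1$, the event that a hint falls in $U$ has mass at most $Cg/n$. At this cost in $H^2$, we may take the hints uniform in $I'$ under $Q_1$.

Sum out the other clusters, and write $m_i=m^g_{u_i}$ for the posteriors in $I'$. Under $Q_1$, the weight $p_T$ is now averaged over the joint posterior of $\sigma'_{u_1},\dots,\sigma'_{u_k}$. We replace that joint law by $\bigotimes_im_i$.

To estimate the cost, reveal the $u_i$ one at a time. They are independent and uniform, so they act as additional hints. By (12), the mean squared $\ell_1$ distance between the two laws is at most $Kk^2[e_h(N_T,g+k)-e_h(N_T,g)]$. The two-sided bound on $p_T$ converts this into a bound on $H^2$.

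After the replacement, the conditional law of the root is $F_T(m)$. Under the true measure it is $m_v^g$, because by exchangeability the item names carry no information. Lemma 11 gives
$$\begin{aligned}e_{h+1}(N,g)\le{}&2\sum_T\mathbb E\big[Z_T(m)\,|F_T(\Pi y)-F_T(m)|^2\big]\\&+\sum_T\Lambda_T\big[e_h(N_T,g+k)-e_h(N_T,g)\big]+C(\zeta_N+g/n).\end{aligned}\tag{13}$$
In the expectation, $I'$ has law $\tilde{\mathbb P}_{N_T}$ and the $u_i$ are independent and uniform.

**Step 2: removing the drift.** Fix $T$. The functions $\phi$ in Algorithm 1 are bounded, and Lipschitz in their second argument. Also $|Y^{(i)}-Y^{(i-1)}|\le|Y^{(i)}-m_u^g|+|Y^{(i-1)}-m_u^g|$. The estimators $\hat s,\hat b_j$ are conditionally unbiased, so their mean squared errors are at most $C\mathcal V_T$, where
$$\mathcal V_T=\sum_{i=-1}^hM^{-(h-i+1)/2}e_i(N_T,g).$$
Here $C$ does not depend on $M$. Outside an event of probability $C(\mathcal V_T+1/n)$, both (2) and $|\hat s-s|\le\eta^2$ hold.

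Condition on $I'$, the hints, the summary and these estimates, and assume that we are outside that event. The pairs $(m_i,y_i)$ are now independent and identically distributed. Until the end of Step 3, $\|\cdot\|$ denotes the conditional $L^2$ norm. Put $d=\|Y^{(h)}-m_u^g\|$. There are two cases.

- If $\hat s>5\eta^2$, then $\|Y^{(h)}-z_u\|>2\eta$, so $d>\eta$. Put $\delta^0=z_u-m_u^g$.
- Otherwise $s\le6\eta^2$, so $d\le4\eta$. Put $\delta^0=Y^{(h)}-m_u^g$.

Obtain $\delta$ from $\delta^0$ by subtracting its mean on each cell $S_j$ with $j\ge1$. In both cases,
$$\|\delta\|\le\min(d,4\eta),\qquad|y_i-m_i-\delta_i|\le\max_j|\hat b_j-b_j|+C\sqrt{\log n/n}.$$
Since $F_T\circ\Pi$ is Lipschitz, we may replace $y_i$ by $m_i+\delta_i$ in (13). This at most doubles the main term, and adds $C\Lambda_T(\mathcal V_T+\log n/n)$. The exceptional event contributes a term of the same form.

Put $\delta_i'=\Pi(m_i+\delta_i)-m_i$. Then $|\delta_i'|\le|\delta_i|$ and $|\delta_i'-\delta_i|\le|\delta_i|^2/c_0$. Let $\varphi$ be 1-Lipschitz and bounded by 1. The function $\varphi(z_u)$ is constant on cells, and $\delta$ is centered on every cell except $S_0$. Hence (2) and $|S_0|\le\eta^2N_T$ give
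$$|\mathbb E\,\varphi(m_i)\cdot\delta_i'|\le2\eta\|\delta\|+\|\delta\|^2/c_0\le C_0\eta\|\delta\|.\tag{14}$$

**Step 3: contraction.** Let $G_i$ be the change in $F_T(m)$ when only $m_i$ is replaced by $m_i+\delta_i'$. Then
$$\Big|F_T(m+\delta')-F_T(m)-\sum_iG_i\Big|\le C^{|T|}\sum_{i<j}|\delta_i||\delta_j|.$$
By independence, this remainder contributes at most $\Lambda_T\|\delta\|^4$.

For $i\ne j$, replace $G_i$ by $\partial_iF_T(m)\delta_i'$ in $\mathbb E[Z_TG_i\cdot G_j]$. The error is at most $\Lambda_T\|\delta\|^3$. As a function of $m_i$, the vector $Z_T(\partial_iF_T)^\top G_j$ is bounded and Lipschitz with constant $\Lambda_T|\delta_j|$. By (14), the cross term is at most $\eta\Lambda_T\|\delta\|^2$.

For the diagonal terms, use (4). The influence $J_i$ is independent of $(m_i,\delta_i)$, and resampling $m_i$ changes $Z_T$ by a bounded factor. Therefore
$$\sum_i\mathbb E[Z_T|G_i|^2]\le C_0\|\delta\|^2\int Z_T\sum_iJ_i^2\ d\,\mathrm{emp}(m^g)^{\otimes k}.$$
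Replacing $\mathrm{emp}(m^g)$ by $\nu_t$, and $N/n$ by 1, changes the integral by at most $\eta\Lambda_T$.

Since $\|\delta\|\le d$ and $\mathbb Ed^2=e_h(N_T,g)$, inequality (13) becomes
$$\begin{aligned}e_{h+1}(N,g)\le{}&\sum_Ta_T\,e_h(N_T,g)+\sum_T\Lambda_T\big[e_h(N_T,g+k)-e_h(N_T,g)\big]\\&+C\sum_T\Lambda_T\mathcal V_T+C(\zeta_N+g/n).\end{aligned}\tag{15}$$
The coefficients $a_T$ do not depend on $N$, $g$ or $h$. By (3) and (5), $\sum_Ta_T\le C_0\chi_r(t,\nu_t)+C_r\eta$.

**Step 4: averaging over the number of hints.** For $\beta\in(1/2,1)$, put
$$E_h=\sum_{N\ge(1-2\epsilon)n+h\log^2n}\ \sum_{g\ge0}(1-\beta)\beta^ge_h(N,g).$$
Shifting $g$ by $k$ multiplies such a sum by at most $\beta^{-k}$. So the second term of (15) contributes at most $E_h\sum_T\Lambda_T(\beta^{-k}-1)$. The correlations between boundary items are thus absorbed into the error being estimated.

We now choose the constants, in this order:

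1. $r$, such that $C_0\sup_t\chi_r(t,\nu_t)\le1/12$;
2. $\eta$, such that $C_r\eta\le1/12$;
3. $\beta$, such that $\sup_t\sum_T\Lambda_T(\beta^{-k}-1)\le1/12$.

The values $g>\log^{3/2}n$ contribute $o(1)$. Using (1), we obtain
$$E_{h+1}\le\tfrac14E_h+C\sum_{i=-1}^hM^{-(h-i+1)/2}E_i+C\log n.$$
Finally choose $M$ so that $C\sum_{j\ge1}(2/\sqrt M)^j\le1/4$. Since $E_{-1},E_0\le2n$, induction gives $E_h\le C'(n2^{-h}+\log n)$. Take $h=\lceil\log_2n\rceil$ and keep the term $g=1$.

**Running time.** Let $W_h$ be the expected number of calls made by $\mathrm{Marg}_h$ at a uniform item under $\mathbb P_N$, maximized over the relevant $N$. By (8) with $\tilde{\mathbb P}=\mathbb P$, the probability of $(T,u,I')$ is at most $\Lambda_TN_T^{-k}\mathbb P_{N_T}(I')$. Hence
$$W_{h+1}\le C\Big(1+\sum_{i\le h}M^{h-i+1}W_i\Big),$$
and $W_h$ grows at most exponentially in $h$. Each call does polynomial work of its own. By Markov's inequality, a suitable polynomial time limit is exceeded with $\mathbb P$-probability at most $n^{-A-1}$. Under an admissible law this probability is at most $1/n$, so the limit adds $O(1)$ to the total error. ∎

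### D.4 Part 3: Proof of Proposition 8

Fix $t\in[C_1\log n/n,1)$. We first show that, for every admissible law, Algorithm 2 satisfies
$$\tilde{\mathbb E}\Big[-\log\mathbb E\big(\sqrt{X/\mathbb P(I)}\,\big|\,I\big)\Big]\le C_2\log n.\tag{16}$$

**Predicting one item.** Let $I_N^\lambda$ be $I_N$ with each item additionally pinned with probability $\lambda$. Adding such pins gives an admissible law for the rate $t+(1-t)\lambda$, so Proposition 7 applies to it.

Let $\tilde p$ be the $\tilde{\mathbb P}$-law of the data of item $N+1$ given $I_N^\lambda$. The new item gets no additional pin, so its pin indicator has rate $t$ in $\hat q=\hat q(\cdot\mid I_N^\lambda)$. We claim that, uniformly in $\lambda$,
$$\sum_{(1-\epsilon)n-1\le N<n}\tilde{\mathbb E}\,KL(\tilde p\,\|\,\hat q)\le C\log n.\tag{17}$$

Let $p$ be the law obtained by drawing the old clusters from their $\tilde{\mathbb P}$-posterior, and then generating the new item according to the model. By convexity and the chain rule, $\tilde{\mathbb E}\,KL(\tilde p\|p)\le D_{N+1}-D_N$. The variational formula for relative entropy gives
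$$KL(\tilde p\|\hat q)\le2KL(\tilde p\|p)+\log\sum p^2/\hat q.$$

Let $\sigma,\sigma'$ be independent samples from that posterior. Given the new item's cluster $a$, its labels are independent under $\hat q$. Expanding the square gives
$$\sum p^2/\hat q=\sum_a\alpha_a\,\mathbb E\prod_u\Big(1+\frac1n(\sigma_u-Y_u)^\top M_{a,u}(\sigma_u'-Y_u)\Big).$$
The matrices $M_{a,u}$ depend only on $a$ and $Y_u$, and are bounded because $w_->0$. All factors are nonnegative. Let $\Xi$ be the sum over $u$ of the second terms in the factors. It is bounded, so the product is at most $e^\Xi\le1+\Xi+C\Xi^2$.

We have $\mathbb E\Xi\le C\|m^0-Y\|^2$, and
$$\mathbb E\Xi^2\le\frac C{n^2}\sum_{u,u'}\big|\mathbb E(\sigma_u-Y_u)(\sigma_{u'}-Y_{u'})^\top\big|^2\le C\,\mathbb E\|m^1-Y\|^2.$$
For the last inequality, condition on $\sigma_{u'}$, which plays the role of a hint. Now (12) and Proposition 7 prove (17).

**Proof of (16).** Fix the permutation, $N_0$, the times, and the random seeds of all calls to Algorithm 1. Let $\pi_0$ and $\tilde\pi_0$ be the posteriors given $I_{N_0}$ under $\mathbb P$ and $\tilde{\mathbb P}$. Averaging over $\xi$ alone gives
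$$\mathbb E\sqrt{X/\mathbb P(I)}=\sqrt{R/\mathbb P(I\mid I_{N_0})}\ \sum_\xi\sqrt{Q(\xi)\pi_0(\xi)}.$$
By Jensen's inequality, twice the left side of (16) is therefore at most
$$\tilde{\mathbb E}\log\frac{\mathbb P(I\mid I_{N_0})}R+2\,\tilde{\mathbb E}\,KL(\tilde\pi_0\|\pi_0)+\tilde{\mathbb E}\log\frac{\pi_0(\sigma_{1:N_0})}{Q(\sigma_{1:N_0})}.$$

The first term can only increase if $\mathbb P$ is replaced by $\tilde{\mathbb P}$. The chain rule and (17) with $\lambda=0$ bound it by $C\log n$. The second term is at most $2A\log n$.

In the third term, factor $\pi_0$ and $Q$ in the order of the times. Given that an item has time $\lambda$, the others form an instance distributed as $I^\lambda_{N_0-1}$. Replacing this item's factor of $\pi_0$ by the corresponding $\tilde{\mathbb P}$-conditional probability can only increase its contribution. By the chain rule, that contribution is then at most the summand of (17) at $N=N_0-1$.

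There are at most $n$ items, and $N_0$ is uniform on at least $\epsilon n$ values. After integrating over $\lambda$, the third term is at most $C\epsilon^{-1}\log n$. This proves (16).

**Conditioning on failure.** Let $\mathcal F$ be the set of instances with $\mathbb E(\sqrt{X/\mathbb P(I)}\mid I)<n^{-C_2}$. It is invariant under permutations, because Algorithm 2 starts by permuting the items. If $\mathbb P(\mathcal F)\ge n^{-A}$, then $\mathbb P(\cdot\mid\mathcal F)$ is admissible and violates (16). Hence $\mathbb P(\mathcal F)<n^{-A}$.

The proposal $Q$ has full support, and for fixed seeds $R$ is a probability kernel from $I_{N_0}$ to $I$. Thus $\sum_I\mathbb E[X\mid I]=1$. By Markov's inequality, $\mathbb E[X\mid I]\le n^A\mathbb P(I)$ outside a further set of probability $n^{-A}$.

For every remaining instance, the Paley–Zygmund inequality gives $X\ge n^{-2C_2}\mathbb P(I)/4$ with probability at least $n^{-2C_2-A}/4$. Let $\bar X$ be the average of $\lceil n^{2C_2+A+1}\rceil$ independent trials. Then $\bar X\ge n^{-C}\mathbb P(I)$ with overall probability at least $1-3n^{-A}$.

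Finally, take $t=s/n$. For the instance with pinned set $[s]$ and pinned clusters $\xi$, put
$$\hat Z(x,\xi)=\frac{\bar X}{t^s(1-t)^{n-s}}.$$
Both assertions follow from permutation invariance and the bound $\binom nst^s(1-t)^{n-s}\ge1/(n+1)$. ∎

### D.5 Part 4: Proofs of Theorems 1 and 2

Consider the tree whose root has the $K^{s_0}=n^{O(1)}$ assignments of $[s_0]$ as children. Each further level assigns one more item. Give the edge above $\xi$ the conductance $c(\xi)=\hat Z(x,\xi)$. At a leaf, use the exact value $c(\xi)=\mathbb P(x,\xi)$. Conductances are generated when first needed, and then stored.

Let $c_{\rm root}$ be the total conductance at the root, and $c_{\rm tot}$ the total over all edges. Call a leaf *good* if every non-root vertex $\xi$ on its path satisfies $c(\xi)\ge n^{-C}\mathbb P(x,\xi)$. Proposition 8 gives
$$\mathbb E\,\pi_x(\text{not good})\le n^{3-A},\qquad\mathbb P\big(c_{\rm tot}>n^{A+3}\mathbb P(x)\big)\le n^{-A}.$$
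Condition on $x$ and on all conductances. Up to an event of probability $O(n^{3-A})$, we may assume that $c_{\rm tot}\le n^{A+3}\mathbb P(x)$ and $\pi_x(\text{good})\ge1/2$. Then $c_{\rm root}\ge n^{-C}\mathbb P(x)/2$.

Run the weighted random walk from the root until it returns. The expected length of this excursion is $2c_{\rm tot}/c_{\rm root}$, which is polynomial. For a set $S$ of leaves, let $\mathcal N(S)$ be the number of visits to $S$. By reversibility,
$$\mathbb E\,c_{\rm root}\mathcal N(S)=\mathbb P(x)\pi_x(S).$$

Starting from a leaf $\sigma$, the expected number of visits to a leaf $\sigma'$ before hitting the root is $c(\sigma')\sum_\xi1/c(\xi)$. The sum is over the edges common to their paths. Therefore
$$\mathbb E\big(c_{\rm root}\mathcal N(\text{good})\big)^2\le2c_{\rm root}\sum_{\xi\text{ on a good path}}\frac{\mathbb P(x,\xi)^2}{c(\xi)}\le2n^{C+A+4}\,\mathbb P(x)^2.$$

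Let $\hat\mu$ be the average of the measure $c_{\rm root}\mathcal N$ over $\lceil n^{C+3A+5}\rceil$ excursions, and let $\hat Z$ be its total mass. Use the second moment for good leaves and the first moment for the others. This gives
$$\mathbb E|\hat Z/\mathbb P(x)-1|\le n^{-A}+2\pi_x(\text{not good}).\tag{18}$$

Output $\hat Z$ and a sample from $\hat\mu/\hat Z$, chosen arbitrarily if $\hat Z=0$. For every $S$, the probability of outputting a point of $S$ given $\hat\mu$ differs from $\hat\mu(S)/\mathbb P(x)$ by at most $|\hat Z/\mathbb P(x)-1|$. Since $\hat\mu(S)/\mathbb P(x)$ has mean $\pi_x(S)$, (18) also bounds the total variation error.

Stopping after a suitable polynomial number of steps changes the output with probability at most $n^{-A}$. Since $A$ is arbitrary, Markov's inequality gives both requirements of tractability. ∎

## E Proof of Theorem 3

When cluster names are not permuted, the optimal estimator maximizes each posterior marginal. By Theorem 2, polynomially many samples estimate these marginals to expected error $n^{-A-2}$. Choosing the most frequent cluster of each item proves the second assertion.

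Now consider the binary symmetric model with $\tau>1$, in scalar notation. Then
$$\mathrm{err}(\hat\sigma)=\tfrac n2\big(1-|\langle\hat\sigma,\sigma\rangle|\big).$$
Let $\sigma^\star(x)$ maximize $\mathbb E[|\langle\cdot,\sigma\rangle|\mid x]$ over $\{\pm1\}^n$. By convexity, it also maximizes this function over $[-1,1]^n$.

Let $f$ be the vector selected in D.2 before its sign is fixed. No pins are needed to compute it. Put $\varsigma=\mathrm{sign}\langle f,\sigma\rangle$, and choose the sign of $\sigma^\star$ so that $\langle\sigma^\star,f\rangle\ge0$.

Apply Lemma 13 at $t=0$, with $\psi=f$ and $\psi=\sigma^\star$. By (10) and the computation in (11), $\|\varsigma f-o\|\le C\sqrt\delta$. So with probability $1-O(n^{-A-2})$,
$$|\langle f,\sigma\rangle|\ge\bar q(0)/2-C\delta,\qquad\big|\langle\sigma^\star,\varsigma\sigma\rangle-\langle\sigma^\star,f\rangle\big|\le C\sqrt\delta.\tag{19}$$

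Outside an event of probability $O(n^{-A-2})$, the conditional probability of (19) given $(x,f)$ is at least $1-\delta$. The optimality of $\sigma^\star$ then gives
$$\langle\sigma^\star,f\rangle\ge\mathbb E\big[|\langle f,\sigma\rangle|\,\big|\,x,f\big]-C\sqrt\delta\ge\bar q(0)/2-C\sqrt\delta.$$
Since $\bar q(0)>0$, for small $\delta$ this and (19) force $\langle\sigma^\star,\varsigma\sigma\rangle>0$. Consequently
$$\mathbb E|\langle\sigma^\star,\sigma\rangle|\le\mathbb E\langle\sigma^\star,\varsigma\sigma\rangle+O(n^{-A-2})\le\frac1n\sum_v\mathbb E\big|\mathbb E[\varsigma\sigma_v\mid x,f]\big|+O(n^{-A-2}).$$

Draw polynomially many samples using Theorem 1. Flip each so that its inner product with $f$ is nonnegative, and let $\hat\sigma$ be their coordinatewise majority. The sample means estimate $\mathbb E[\varsigma\sigma_v\mid x,f]$ to expected error $O(n^{-A-2})$. Hence
$$\mathbb E|\langle\hat\sigma,\sigma\rangle|\ge\mathbb E\langle\hat\sigma,\varsigma\sigma\rangle\ge\mathbb E|\langle\sigma^\star,\sigma\rangle|-O(n^{-A-2}).$$
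Multiplying by $n/2$ proves the theorem. ∎
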